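\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\Nil{\mathcal{N}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\s{\mathfrak{s}}
\def\t{\mathfrak{t}}
\def\sltwo{\mathfrak{sl}_2}
\def\ad{\mathrm{ad}}
\def\ev{\mathrm{ev}}
\def\Gr{\mathbf{Gr}}
\def\l{\lambda}
\def\<#1,#2>{\langle #1,#2\rangle}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\def\proof{\noindent\textbf{Proof:}\quad}
\def\proofof#1{\noindent\textbf{Proof of #1:}\quad}
\def\qed{\ensuremath{\quad\Box}\par\medskip}
\begin{document}
\title{An upper bound for the pseudoindex of Fano manifolds
       with degenerate minimal rational tangents}
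\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
 We consider Fano manifolds of Picard number one and dimension $N$ whose
 minimal rational curves through a general point do not span the tangent
 space. We prove that the pseudoindex is at most $(N+1)/2$ and classify the
 extremal manifolds. Apart from twistor spaces of Wolf spaces there are
 exactly two, of dimensions $7$ and $9$, and neither is homogeneous.
 As a corollary we obtain the sharp bound, with all equality cases, for the
 index of a Fano manifold carrying a non--zero twisted one--form. The
 classification of contact Fano manifolds is the non--degenerate case.
\end{abstract}

\section{Introduction}
 The twistor space of a quaternionic K\"ahler manifold $M^{4n}$ of positive
 scalar curvature is a Fano manifold $Z$ of dimension $N=2n+1$. It carries a
 contact form $\eta\in H^0(Z,\Omega^1\otimes L)$, and $-K_Z=(n+1)L$. The twistor
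 spaces of the Wolf spaces are the adjoint varieties of the simple Lie algebras
 \cite{wolf}. The Hilbert polynomial of $(Z,L)$, introduced by S.~Salamon
 \cite{sala} and bounded by U.~Semmelmann and G.~Weingart \cite{sw}, was studied
 largely in the hope of showing that there are no other examples. This
 conjecture of C.~LeBrun and S.~Salamon \cite{ls} has recently been proved
 \cite{openai,hlw}, see also \cite{fu,ye}. These results assume that
 $\eta\wedge(d\eta)^n$ vanishes nowhere.

 Here we show that the twistor spaces are singled out, up to two exceptions,
 by a much weaker property in which no contact form appears. Let $X$ be a
 Fano manifold. The degree of a curve $C$ is $-K_X\cdot C$. The
 {\it pseudoindex} $\iota$ of $X$ is the least degree of a rational curve,
 and its {\it length} $\ell$ is the least degree of a free rational curve.
 We call the free rational curves of degree $\ell$ {\it lines}, and write
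 $D_x\subset T_xX$ for the span of the tangent directions of all lines through a
 general point $x$. We say that $X$ has {\it degenerate minimal rational
 tangents} if $D_x\neq T_xX$.

 \begin{Theorem}\label{main}
  Let $X$ be a Fano manifold of Picard number one and dimension $N$ with
  degenerate minimal rational tangents. Then
  $$
   \iota\;\;\leq\;\;\ell\;\;\leq\;\;\frac{\dim D_x+2}{2}
   \;\;\leq\;\;\frac{N+1}{2}\ .
  $$
  The manifolds of this kind with $\iota=(N+1)/2$ are exactly the adjoint
  varieties of the simple Lie algebras not of type $A$ or $C$, and the two
  horospherical varieties $X_7$ and $X_9$ of Section~\ref{examples}.
 \end{Theorem}

 The proof attaches a tangent vector to every rational curve of degree $2\ell$
 with two marked points. The use of such curves, transverse to the
 distribution, and of a descent from a finite cover comes from the recent work
 on the contact case, see in particular \cite{hlw}. As far as we know, a
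 section of $L\boxtimes L$ built from these curves also underlies
 \cite{openai}. We use none of the results of these papers. The construction
 below works for distributions of any corank, with arbitrary singularities
 and a possibly degenerate Levi form.

 Section~\ref{lines} collects facts about lines. In Section~\ref{bounds} we
 reduce the theorem to three propositions and derive corollaries, among them
 a bound for the index in the presence of a twisted one--form.
 Section~\ref{examples} describes the extremal manifolds. The first two
 propositions are proved in Section~\ref{conics}. The third is a statement about
 group actions, and its proof in Section~\ref{orbits} does not depend on the
 study of conics.

\section{Lines and the Levi Form}\label{lines}
 Throughout, $X$ is a complex Fano manifold of Picard number one and dimension
 $N$. It is simply connected, its Picard group is $\mathbb{Z}$, and every
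 non--zero effective divisor is ample. There is a dense Zariski open set
 $X^\circ$ such that every rational curve of degree at most $2\ell$ meeting
 $X^\circ$ is free, and so has degree at least $\ell$. We use the following
 standard facts, see \cite[II.3, IV.2]{kollar} and \cite[Sections 1, 2]{hwang}.
 \begin{itemize}
 \item[(L1)] The lines form finitely many smooth families with smooth evaluation
  maps. A general member of each family avoids a given subset of codimension
  two, and meets a given prime divisor transversally in general points.
 \item[(L2)] A general line is {\it standard}: the pull--back of $TX$ is
  $\O(2)\oplus\O(1)^{\ell-2}\oplus\O^{N-\ell+1}$. We write $T^+$ for its
  positive part, of rank $\ell-1$. The lines through a general point $x$ form a
  smooth variety $\K_x$ of pure dimension $\ell-2$, and the general member of
  each component is standard. At a standard line the tangent map
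  $\K_x\dashrightarrow\P(T_xX)$ is an immersion, and its image has affine
  tangent space $T^+_x$.
 \item[(L3)] No proper integrable distribution contains the tangent directions
  of the general lines.
 \end{itemize}

 Assume now that the minimal rational tangents are degenerate. The spaces $D_x$
 define a saturated subsheaf $D\subset TX$, which is a subbundle outside a set
 of codimension two. By continuity every line is tangent to $D$ wherever $D$
 is a subbundle, and $T^+\subset D$ by (L2). Every automorphism of $X$ preserves
 $D$, hence so does every global vector field. The Levi form
 $$
  \omega:\;\Lambda^2D\longrightarrow TX/D\,,\qquad
  \omega(a,b)\;=\;[a,b]\bmod D\,,
 $$
 is non--zero by (L3). We call two components of $\K_x$, possibly equal,
 {\it paired} if $\omega(a_1,a_2)\neq0$ for the tangent vectors $a_1,a_2$ of
 their general members. Since $D_x$ is spanned by tangent vectors of lines,
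 paired components exist.

 \begin{Lemma}\label{isotropic}
  At a general point of a general line the space $T^+$ is isotropic for $\omega$.
 \end{Lemma}

 \proof
 The lines in a component of $\K_x$ sweep out a subvariety. At a general point
 $y$ of a general such line its tangent space is $T^+_y\subset D_y$. So the
 subvariety is an integral manifold of $D$ near $y$.
 \qed

\section{Bounds for the Length and the Index}\label{bounds}
 In this section we state three propositions and draw their consequences.
 In the first two, $X$ is assumed to have degenerate minimal rational tangents.

 \begin{Proposition}\label{transversal}
  General lines in two paired components of $\K_x$ satisfy
  $T_1^+\cap T_2^+=0$ in $T_xX$.
 \end{Proposition}

 \begin{Proposition}\label{fields}
  Suppose that $\iota=(N+1)/2$. Let $G$ be the identity component of the
  automorphism group of $X$ and $\g$ its Lie algebra. Then $\g$ has an ideal
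  $\n$ such that $\g/\n$ is simple and not of type $A$ or $C$, and an
  $\sltwo$--triple $(e,h,f)$ with the following properties.
  \begin{itemize}
  \item[(i)] The eigenspaces of $\ad\,h$ satisfy $\g_k=0$ for $|k|\geq3$ and
   $\g_2=\C e$, and $e\notin\n$.
  \item[(ii)] $G$ has an open orbit $O\subset X$, equivariantly isomorphic to
   $G\cdot[e]\subset\P(\g)$, whose complement has codimension at least two.
   The bundle $\O(1)$ extends from $O$ to an ample line bundle $L$ on $X$.
  \end{itemize}
 \end{Proposition}

 \begin{Proposition}\label{classification}
  A Fano manifold satisfying the conclusions of Proposition~\ref{fields} is
  the adjoint variety of $\g/\n$, or $X_7$, or $X_9$.
 \end{Proposition}

 By Proposition~\ref{transversal} we have $2(\ell-1)\leq\dim D_x\leq N-1$,
 which is the inequality of Theorem~\ref{main}. The other two propositions show
 that an extremal manifold belongs to our list, and the converse is checked in
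 Section~\ref{examples}. The inequality alone gives a criterion for
 non--degeneracy:

 \begin{Corollary}\label{span}
  On a Fano manifold of Picard number one with $\ell\geq N/2+1$, the lines
  through a general point span the tangent space.
 \end{Corollary}

 J.-M.~Hwang and N.~Mok proved this, for a single family of lines, when the
 variety of tangent directions is smooth (see \cite[Section 2]{hwang}). Their
 argument rests on Zak's theorem on tangencies. That variety can be singular
 \cite{hk}, and Corollary~\ref{span} makes no assumption on it.

 \begin{Corollary}\label{forms}
  Let $X$ be a Fano manifold of Picard number one and dimension $N$, and let
  $L$ be an ample line bundle with $H^0(X,\Omega^1\otimes L)\neq0$. Write
  $-K_X\equiv iL$ with $i\in\mathbb{Q}$. Then
  $$
   i\;\;\leq\;\;\frac{N+1}{2}\ .
  $$
  Equality holds exactly for $(\P^N,\O(2))$ and for the extremal manifolds of
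  Theorem~\ref{main} with the ample generator of their Picard group.
 \end{Corollary}

 \proof
 Suppose that $i\geq(N+1)/2$, and let $k$ be the $L$--degree of a line. Then
 $\iota\geq i$ and $\ell=ki\leq N+1$. If $k\geq2$, then $k=2$ and $\ell=N+1$.
 A Fano manifold of length $N+1$ is $\P^N$ \cite{cms,kebekus}, so
 $(X,L)=(\P^N,\O(2))$. If $k=1$, a section of $\Omega^1\otimes L$ pulls back to
 a section of $\O(-1)$ on every line and so annihilates $D$. Hence the minimal
 rational tangents are degenerate, and Theorem~\ref{main} applies with
 $\iota=\ell=i$. For the converse see Section~\ref{examples}.
 \qed

 A contact form gives equality in Corollary~\ref{forms}. On $X_7$ and $X_9$
 every section of $\Omega^1\otimes L$ annihilates the hyperplane distribution
 $D$, whose Levi form is degenerate, so these two are not contact manifolds.
 For twistor spaces of higher Picard number we have the classification in
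 \cite{ls}, and the twistor space determines the metric up to scale
 \cite{lebrun}. In this way we recover the theorem of \cite{openai,hlw}:

 \begin{Corollary}
  A compact quaternionic K\"ahler manifold of positive scalar curvature and
  dimension at least $8$ is a Wolf space.
 \end{Corollary}

\section{The Wolf Spaces and Two Horospherical Varieties}\label{examples}
 Let $\s$ be a complex simple Lie algebra with simply connected group $S$,
 highest root $\l$ and highest root vector $e$. We write $\Nil$ for the closure
 of the orbit $S\cdot e$. The {\it adjoint variety} is $W=\P(\Nil)=S/P$, of
 dimension $2r+1$ say. We normalize the invariant form $\kappa$ of $\s$ by
 \begin{equation}\label{kappa}
  (\ad\,e)^2\sigma\;=\;-2\,\kappa(e,\sigma)\,e\qquad(\sigma\in\s)\,.
 \end{equation}
 The contact form $\eta_W$ takes values in $L_W=\O(1)$. On the vector field
 induced by $\sigma$ it has the value $\kappa(e,\sigma)$ at $[e]$. Moreover
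 $-K_W=(r+1)L_W$, see \cite{beauville}.

 Types $A$ and $C$ correspond to the Wolf spaces $\Gr_2(\C^{r+2})$ and $\H P^r$.
 In these cases $L_W$ is a sum of two non--zero effective divisors. In all other
 cases $P$ is a maximal parabolic subgroup and $L_W$ generates the Picard group.
 The tangent directions of the lines through a point then form an irreducible
 variety of dimension $r-1$ spanning the contact hyperplane
 (see \cite[Section 1]{hwang}).

 Now let $\s$ be of type $G_2$ with its $7$--dimensional representation $U$, or
 of type $B_3$ with its $8$--dimensional spin representation $U$. In both cases
 the subspace $U_1\subset U$ on which $\l^\vee$ has weight one is a $P$--invariant
 plane. Its two weights $\nu_1,\nu_2$ satisfy $\nu_1+\nu_2=\l$. The set
 $$
  V\;\;:=\;\;S\cdot\{\,[e+u]\;:\;u\in U_1\,\}\;\;\subset\;\;\P(\s\oplus U)
 $$
 is the total space of a vector bundle of rank two over $W$ with determinant
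 $L_W$. We denote its closure by $X_7$ for $G_2$ and by $X_9$ for $B_3$, the
 subscript being the dimension. The closure is obtained by adding the closed
 orbit in $\P(U)$, a quadric of dimension $5$ or $6$ respectively.
 B.~Pasquier \cite{pasquier} showed that $X_7$ and $X_9$ are non--homogeneous
 Fano manifolds of Picard number one. They are the horospherical varieties
 $(G_2,\omega_2,\omega_1)$ and $(B_3,\omega_2,\omega_3)$ of his classification.

 Since $V$ has complement of codimension at least two, we find
 $-K=(r+2)L$ for $L=\O(1)$, where $r+2=(N+1)/2$. For the same reason $\eta_W$
 pulls back to a section of $\Omega^1\otimes L$. Its Levi form has a
 two--dimensional kernel.

 Thus every manifold listed in Theorem~\ref{main} satisfies
 $-K=\frac{N+1}2L$ and carries a non--zero section of $\Omega^1\otimes L$. None
 of them is a projective space. As in the proof of Corollary~\ref{forms}, their
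 lines have $L$--degree one and are tangent to the kernel of this section. So
 their minimal rational tangents are degenerate and $\iota=(N+1)/2$.

 The Hilbert polynomial cannot separate the exceptions from the twistor spaces.
 Indeed $X_7$ is a degeneration of the twistor space of $\Gr_4(\R^7)$ \cite{pp}.

\section{Conics and Their Vector Fields}\label{conics}
 We fix two paired components. Let their common point vary, and mark one further
 point on each of the two lines. This gives an irreducible family $B$ of stable
 maps of genus zero with two marked points. Both lines are free. So $B$ lies in
 a unique component $\M$ of the moduli space of stable maps, of dimension
 $N+2\ell-1$, which is smooth at the general point of $B$. There $B$ is the
 divisor defined by the smoothing parameter of the node \cite{fp}. We replace
 $\M$ by its normalization, a projective variety with evaluation map
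 $\ev=(\ev_0,\ev_\infty):\M\to X\times X$.

 The members of $\M$ with irreducible domain will be called {\it conics}. We
 write them as maps $c:\P^1\to X$ with marked points $u=0$ and $u=\infty$, and
 put $w=1/u$. Choose a rational one--form $\eta$ annihilating $D$ such that
 $d\eta(a_1,a_2)\neq0$ at the node of a general member of $B$. Shrink $X^\circ$
 so that $\eta$ is regular and $D$ is a subbundle on it. For a conic with
 $c(0)\in X^\circ$ we define
 \begin{equation}\label{vector}
  v(c)\;\;:=\;\;\eta\Big(\frac{dc}{du}(0)\Big)\;\frac{dc}{dw}(\infty)
  \;\;\in\;\;T_{c(\infty)}X\ .
 \end{equation}
 This is unchanged by rescaling $u$. So $v$ is a rational section of
 $\ev_\infty^*TX$ on $\M$.

 \begin{Lemma}\label{regular}
  The section $v$ is regular on $\ev^{-1}(X^\circ\times X^\circ)$. If
  $\iota=\ell$, it is regular on $\ev^{-1}(X^\circ\times X)$.
 \end{Lemma}

 \proof
 Since $\M$ is normal, it suffices to test $v$ on discs whose centre lies in
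 the given set and whose general point is a conic. After a base change such a
 disc, with coordinate $t$, carries a family $F$ of stable maps. If the marked
 points lie on the same component of the central fibre, we contract the other
 components. We obtain a family of smooth curves on which $F$ is holomorphic
 near the marked points, and so $v$ is holomorphic.

 Otherwise a node separates the marked points. By stability $F$ is non--constant
 on both parts into which this node divides the central fibre. The first part
 has a non--constant component meeting $X^\circ$, so its degree is at least
 $\ell$. Under either hypothesis the same bound holds for the second part.
 Hence both parts have degree exactly $\ell$, and the only non--constant
 component of the first part is a line. There is no second separating node,
 because the piece between two such nodes would be constant and unmarked,
 and hence unstable.

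 After contracting the unmarked components, the family has the form
 $\{zz'=t^m\}$ with $z,z'\in\P^1$, and the marked points are $z=\infty$ and
 $z'=\infty$. With the local coordinates $u=1/z$ and $u'=1/z'$ we have
 $w=t^mu'$. Therefore
 \begin{equation}\label{pole}
  v\;=\;t^{-m}\,\gamma(t)\,\frac{\partial F}{\partial u'}\Big|_{u'=0}\,,
  \qquad
  \gamma(t)\;:=\;\eta\Big(\frac{\partial F}{\partial u}\Big|_{u=0}\Big)\,.
 \end{equation}
 Over $\C[t]/(t^m)$ the node persists. So the first part, with the node as an
 additional marked point, is deformed over this ring as a stable map of degree
 $\ell$. Its deformation space is smooth, and the general deformation is an
 irreducible line, which is tangent to $D$. Thus the function corresponding to
 $\gamma$ vanishes identically on the deformation space, and
 $\gamma\equiv0\bmod t^m$.
 \qed

 \begin{Lemma}\label{nonzero}
  At a general point $b\in B$, the vector $v(b)$ is a non--zero tangent vector
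  of the second line. The conics close to $b$ are transverse to $D$ at both
  marked points.
 \end{Lemma}

 \proof
 Take a smoothing $zz'=t$ transverse to $B$, and write
 $F^*\eta=\alpha\,dz+\beta\,dz'$ near the node. Both lines are tangent to $D$,
 so $\alpha=z'\alpha_1$ and $\beta=z\beta_1$ with holomorphic $\alpha_1,\beta_1$.
 On the fibres we get
 $$
  t^{-1}F^*\eta\;=\;(\alpha_1-\beta_1)\,\frac{dz}{z}\,,
  \qquad(\beta_1-\alpha_1)(0,0)\;=\;d\eta(a_1,a_2)\;\neq\;0\,.
 $$
 So $t^{-1}F^*\eta$ restricts to a non--zero meromorphic form on each of the two
 lines. It does not vanish at general marked points, and both claims follow
 from this and (\ref{pole}).
 \qed

 \proofof{Proposition \ref{transversal}}
 Let $b\in B$ be general and $\ev(b)=(p,x)$. By Lemma~\ref{regular}, $v$ maps the
 projective variety $\ev^{-1}(p,x)$ holomorphically to the vector space $T_xX$.
 Hence
 \begin{equation}\label{constant}
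  v\ \mbox{ is locally constant on }\ \ev^{-1}(p,x)\,.
 \end{equation}
 A vector in the kernel of the differential of $\ev|_B$ at $b$ is a pair of
 sections of $TX$ along the two lines, vanishing at $p$ and $x$ respectively and
 agreeing at the node, modulo reparametrization. Evaluation at the node
 identifies this kernel with $T_1^+\cap T_2^+$. By generic smoothness it is the
 tangent space of the fibre of $\ev|_B$.

 Along this fibre the tangent direction of the second line at $x$ is constant,
 by (\ref{constant}) and Lemma~\ref{nonzero}. By (L2) the second line itself is
 then constant, so $T_1^+\cap T_2^+\subset\C a_2$. Exchanging the lines gives
 $T_1^+\cap T_2^+\subset\C a_1$. The vectors $a_1$ and $a_2$ are independent,
 since $\omega(a_1,a_2)\neq0$.
 \qed

 From now on we assume $\iota=(N+1)/2$. By the inequality just proved,
 $\ell=\iota$, the distribution $D$ has corank one, and
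 \begin{equation}\label{sum}
  D_x\;=\;T_1^+\oplus T_2^+
 \end{equation}
 for general lines in any two paired components. We put $L:=(TX/D)^{**}$. From
 here on $\eta$ denotes the projection $TX\to L$, which vanishes only in
 codimension two. Once a point $p$ is fixed, we choose a basis of $L_p$ and
 regard $\eta_p$ as a covector in (\ref{vector}).

 \begin{Lemma}\label{balanced}
  The map $\ev$ is surjective and generically finite. A general conic satisfies
  $c^*TX\cong\O(2)\oplus\O(1)^{N-1}$.
 \end{Lemma}

 \proof
 We have $\dim\M=2N$, and $\ev|_B$ is an immersion at a general point $b$. If
 $\ev$ were not dominant, its fibre through $b$ would contain a curve through
 $b$ not contained in $B$. Along this curve $v=v(b)$ is a non--zero vector in
 $D_x$, by (\ref{constant}). But $v$ is tangent to the conics of the curve, and
 these are transverse to $D$ by Lemma~\ref{nonzero}. So $\ev$ is dominant.
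 Hence $c^*TX$ is ample for a general conic, and its degree is $N+1$.
 \qed

 We call a conic {\it balanced} if it has this splitting type. At a balanced
 conic $\ev$ is \'etale, and the tangent direction at a marked point depends
 submersively on the conic.

 Fix a general point $p$ and a component $Y$ of $\ev_0^{-1}(p)$. Let
 $Y\to X'\to X$ be the Stein factorization of $\ev_\infty$. By
 Lemma~\ref{regular}, $v$ is a holomorphic section of the pull--back of $TX$ to
 the finite cover $X'$. We regard it as a multi--valued vector field on $X$. Its
 general value is not in $D$. Moving the second marked point along a conic
 $c\in Y$ shows that the corresponding branch of $v$ is given along $c$ by
 \begin{equation}\label{along}
  v\;=\;\eta_p(c'(0))\,\partial_w\;=\;-\,\eta_p(c'(0))\,u^2\,\partial_u\,.
 \end{equation}

 \begin{Lemma}\label{descent}
  Let $C$ be a general line of any family. On each component of the
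  normalized preimage of $C$ in $X'$, the image of $v$ in the trivial bundle
  $TX/T^+$ is constant. Moreover:
  \begin{itemize}
  \item[(a)] The section $\eta(v)$ of $L$ is single--valued.
  \item[(b)] If every component of $\K_x$, for general $x$, is paired with
   itself, then $v$ is single--valued.
  \end{itemize}
 \end{Lemma}

 \proof
 The first statement holds because a holomorphic map from a compact connected
 curve to a vector space is constant. Since $X$ is simply connected, the
 monodromy of $v$ is generated by conjugates of small loops around general
 points of branch divisors. Let $\Delta$ be such a divisor. It is ample, so by
 (L1) a general line meets it transversally at a general point $z$.

 Let $d$ be the difference of a branch of $v$ near $z$ and its continuation
 around $\Delta$. The loop can be chosen inside the line, or inside any nearby
 line. By the first statement $d$ lies in $T^+$ along all these lines. So at a
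 general point $x$ near $z$, the vector $d(x)$ lies in $T^+_x$ for an open set
 of lines in some component of $\K_x$. In particular $d(x)\in D_x$, which proves
 (a). Under the hypothesis of (b), Proposition~\ref{transversal} gives $d(x)=0$.
 \qed

 \begin{Lemma}\label{degree}
  Conics have $L$--degree two, and $L$ is the ample generator of the Picard
  group. Every branch of $v$ preserves $D$.
 \end{Lemma}

 \proof
 A general conic avoids the zeros of $\eta$ and is not tangent to $D$. So its
 $L$--degree is at least two. If it is larger, the conic is tangent to $D$
 somewhere, and we mark such a point as $u=0$. As the conic is balanced, we can
 deform it, keeping the tangency, until $c(0)$ is a general point $p$. For the
 component $Y$ containing it, $v$ then vanishes along a divisor of $Y$ at whose
 general point $Y\to X$ is \'etale. So $v$ vanishes along a divisor of $X'$.
 Some component of the preimage of a general line meets this divisor. On that
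 component $v\in T^+\subset D$ by Lemma~\ref{descent}, although the general
 value of $v$ is not in $D$. Hence conics have $L$--degree two. Lines then have
 $L$--degree one, and $L$ is the ample generator.

 Let $H$ be the space of parametrized balanced conics in $Y$ normalized by
 $\eta_p(c'(0))=1$. The translations of $w$ act on $H$. Evaluation at $w=0$ is
 an \'etale map $H\to X$, and by (\ref{along}) it takes the generator of the
 translations to $v$. For a tangent vector $\delta c$ of $H$, the section
 $\eta(\delta c)$ of $c^*L=\O(2)$ vanishes to second order at $u=0$. So it
 vanishes either identically or at no other point. The condition
 $\delta c(w)\in D$ is therefore independent of $w$, which says that the
 translations preserve the pull--back of $D$.
 \qed

 Let $\n\subset\g$ be the ideal of vector fields tangent to $D$. Then $\eta$
 identifies $\s:=\g/\n$ with a subspace of $H^0(X,L)$. The following lemma uses
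 the calculus of extremal elements, for which compare \cite{csuw}.

 \begin{Lemma}\label{quotient}
  The Lie algebra $\s$ is simple and not of type $A$ or $C$. The linear system
  $\s$ defines a dominant rational map $\varphi$ from $X$ to the adjoint variety
  $W$ of $\s$, with $\varphi^*\eta_W=\eta$. Every component of $\K_x$ is paired
  with itself.
 \end{Lemma}

 \proof
 The mean $\bar v$ of the branches of $v$ is a global vector field. By
 Lemma~\ref{descent}, $s_p:=\eta(v)=\eta(\bar v)$ is a non--zero element of
 $\s$. The local field $\bar v-v$ lies in $D$ and preserves $D$, so it belongs
 to the kernel $\mathcal{C}$ of the Levi form. For $\xi\in\g$ it follows that
 $(\ad\,\bar v)^2\xi\equiv(\ad\,v)^2\xi$ modulo $D$.

 Along a general conic in $Y$ we have $c^*TX=T\P^1\oplus c^*D$, and $v$
 preserves both summands. From (\ref{along}) and
 $(\ad\,u^2\partial_u)^2\partial_u=2u^2\partial_u$ we get
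 $\eta((\ad\,v)^2\xi)=-2\,\eta_p(\xi)\,\eta(v)$ along the conic. These conics
 sweep out a dense subset of $X$, so
 \begin{equation}\label{extremal}
  (\ad\,s_p)^2\sigma\;=\;-2\,\sigma(p)\,s_p\qquad(\sigma\in\s)\,.
 \end{equation}
 A non--zero ideal of $\s$ contains a section with $\sigma(p)\neq0$ for general
 $p$. By (\ref{extremal}) it contains $s_p$ and is not abelian. Thus $\s$ is
 semisimple and any two non--zero ideals intersect, so $\s$ is simple.

 By (\ref{extremal}) the element $s_p$ is nilpotent and $(\ad\,s_p)^2$ has rank
 one. In a Jacobson--Morozov grading for $s_p$ the top piece is therefore
 $\C s_p$, so $s_p\in\Nil$. Comparison with (\ref{kappa}) gives
 $\sigma(p)=\kappa(s_p,\sigma)$. This means that $\varphi(p)=[s_p]\in W$. The
 map $\varphi$ is equivariant, hence dominant.

 The forms $\varphi^*\eta_W$ and $\eta$ agree on the fields $\xi\in\g$. For a
 local section $k$ of $\mathcal{C}$ we have $[k,\xi]\in D$. So $k$ annihilates
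 the sections $\eta(\xi)$ by Lie derivative, and $d\varphi(\mathcal{C})=0$. The
 conics through a general point $x$ have general tangent directions. Hence the
 values $v(x)$ for varying $p$ span $T_xX$, and $T_xX=\g(x)+\mathcal{C}_x$. This
 proves $\varphi^*\eta_W=\eta$.

 Since $L$ generates the Picard group, the base locus of $\varphi$ has
 codimension at least two, and $L=\varphi^*L_W$ is not a sum of two non--zero
 effective divisors. This excludes types $A$ and $C$.

 Finally, a general line avoids the base locus and is mapped isomorphically
 onto a line in $W$. In particular it is not tangent to $\mathcal{C}$, so every
 component $\K$ of $\K_x$ is paired with some component. By (\ref{sum}) and
 Lemma~\ref{isotropic}, $d\varphi(T^+)$ is a Lagrangian subspace of the contact
 hyperplane of $W$ for a general member of $\K$. So the image of $\K$ has
 dimension $r-1$, and it is dense in the irreducible variety of line directions
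 of $W$. That variety spans the contact hyperplane. Hence $\K$ is paired with
 itself.
 \qed

 \proofof{Proposition \ref{fields}}
 By Lemmas~\ref{descent} and \ref{quotient}, $v$ is a global vector field, which
 we now call $e_p$. The conics in $Y$ have general tangent directions at $p$.
 So (\ref{along}) gives, in local coordinates $y$ centred at $p$,
 \begin{equation}\label{jet}
  e_p\;=\;-\,\eta_p(y)\,y\;+\;O(|y|^3)\,.
 \end{equation}
 A vector field vanishing to third order at $p$ vanishes on all balanced conics
 through $p$ and hence is zero. Thus (\ref{jet}) characterizes $e_p$. In
 particular $e_p$ does not depend on $Y$, it depends linearly on the covector
 $\eta_p$, and $p\mapsto[e_p]$ is $G$--equivariant. The values $e_p(x)$ span
 $T_xX$ at a general point $x$, so $G$ has an open orbit $O$.

 The point $p$ is the limit of a general flow line of $e_p$. So $p\mapsto[e_p]$
 embeds $O$ into $\P(\g)$, and $L|_O=\O(1)$. A general conic is tangent to the
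 fields attached to two of its points, and these generate a transitive group on
 it. It therefore lies in $O$. As it meets every divisor, $X\setminus O$ has
 codimension at least two.

 On a general conic through $p$ we have $c^*D\cong\O(1)\otimes\C^{N-1}$. The
 field $e_p$ acts on this bundle by the standard lift of (\ref{along}) plus an
 endomorphism of $\C^{N-1}$. The endomorphism is zero, because $e_p$ vanishes to
 second order at $p$. So $(\ad\,e_p)^2$ annihilates the sections of $c^*D$, and
 (\ref{extremal}) lifts to
 $$
  (\ad\,e_p)^2\xi\;=\;-2\,\eta_p(\xi)\,e_p\qquad(\xi\in\g)\,.
 $$
 For general $p$ and $x$ we may normalize so that
 $\eta_p(e_x)=\eta_x(e_p)=\kappa(s_p,s_x)=1$. Then $e:=e_p$, $f:=e_x$ and
 $h:=[e,f]$ form an $\sltwo$--triple. Since $(\ad\,e)^2$ has image $\C e$,
 property (i) follows.
 \qed

\section{Open Orbits of Extremal Elements}\label{orbits}
 We now prove Proposition~\ref{classification}. Our tool is the
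 Bia\l{}ynicki-Birula decomposition \cite{bb}. Comparing weights along invariant
 curves is a method that was applied to contact manifolds in \cite{bww}.

 Choose a Levi subalgebra of $\g$ containing $e,h,f$. One of its simple ideals
 maps isomorphically onto $\g/\n$, and we call it $\s$. It contains the triple,
 because $\g_{\pm2}$ are one--dimensional. We use the notation of
 Section~\ref{examples}, and choose a maximal torus $T\subset S$ with $e=e_\l$
 and $h=\l^\vee$. As an $\s$--module, $\g=\s\oplus\n$ and
 $\n=\n_{-1}\oplus\n_0\oplus\n_1$.

 The embedding $O\subset\P(\g)$ extends to an equivariant map
 $\varepsilon:L^{-1}\to\g$ on all of $X$. Its $\s$--component
 $\varphi:L^{-1}\to\s$ takes values in $\Nil$ and has no zeros on $O$. Let
 $p=[e]\in O$. The normalizer of $\C e$ is $\g_{\geq0}$, so
 $T_pX=\g_{-1}\oplus\g_{-2}$ and $N=\dim W+\dim\n_{-1}$. If $\n_{-1}=0$, the
 compact orbit $S\cdot p\cong W$ is all of $X$. We therefore assume
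 $\n_{-1}\neq0$.

 The {\it weight} of a $T$--fixed point is the weight of the fibre of $L^{-1}$.
 For a long root $\alpha$, the {\it $\alpha$--level} of a weight $\nu$ is
 $\<\nu,\alpha^\vee>$. Fixed points of $\alpha^\vee$ have a level in the same
 way, and for $\alpha=\l$ we just say level. All tangent weights at $p$ have
 negative level. So $p$ is the only fixed point of maximal level, and this level
 is $2$. By the action of the Weyl group, for each long root $\alpha$ there is a
 unique fixed point $p_\alpha\in O$ of $\alpha$--level $2$. It has weight
 $\alpha$, and all $\alpha$--levels lie in $[-2,2]$.

 Let $z$ be a $T$--fixed point of weight $\nu$, and $\mu$ a weight of $T_zX$ of
 positive $\alpha$--level. By \cite{bb} there is a $T$--invariant rational curve
 leaving $z$ smoothly with tangent weight $\mu$. Its other end has weight
 $\nu+k\mu$, where $k\geq1$ is its $L$--degree. Such a weight $\mu$ exists
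 unless $z=p_\alpha$. The same holds with $\alpha^\vee$ in place of $T$.

 \begin{Lemma}\label{levelone}
  \begin{itemize}
  \item[(a)] At a fixed point of $\l^\vee$ of level $\pm1$ we have
   $\varepsilon\neq0$.
  \item[(b)] Let $z$ be a $T$--fixed point of weight $\nu$ with $\varphi(z)=0$.
   The image of $d\varphi_z$ is spanned by root vectors of long roots, any two
   of which differ by a root. It contains $e_\alpha$ for every long root with
   $\<\nu,\alpha^\vee>=1$.
  \item[(c)] If moreover $\nu\neq0$, then $\s$ is of type $G_2$ or $B_3$ and
   $\nu$ is a weight of $U$.
  \end{itemize}
 \end{Lemma}

 \proof
 A fixed point $z$ of $\alpha$--level one is joined to $p_\alpha$ by an
 invariant curve of $L$--degree one. On this curve $\varepsilon$ is the linear
 map spanned by $\varepsilon(z)$ and $e_\alpha$. It is non--constant near
 $p_\alpha$, so $\varepsilon(z)\neq0$. This proves (a). If $\varphi(z)=0$, then
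 $\varphi$ is a linear multiple of $e_\alpha$ on the curve, so $e_\alpha$ lies
 in the image of $d\varphi_z$.

 This image is a $T$--invariant linear subspace of the closed cone $\Nil$. So it
 is spanned by long root vectors. If it contains $e_\alpha$ and $e_\beta$, then
 $\beta-\alpha$ is a tangent weight of $W$ and hence a root. This proves (b).

 For (c), note that $z\notin O$. So $|\<\nu,\alpha^\vee>|\leq1$ for all long
 roots, and up to the Weyl group $\nu$ is a fundamental weight of level one. By
 (b), no two orthogonal long roots both pair to one with $\nu$. For $E_8$ there
 is no fundamental weight of level one. In the following cases an orthogonal
 pair exists:
 \begin{itemize}
 \item $\nu=\epsilon_1$ for $B_m$, $D_m$ and $F_4$, with the roots
  $\epsilon_1\pm\epsilon_2$;
 \item the spin weights of $B_m$ and $D_m$ for $m\geq4$, with the roots
  $\epsilon_1+\epsilon_2$ and $\epsilon_3+\epsilon_4$, up to a diagram
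  automorphism;
 \item the minuscule weights of $E_6$ and $E_7$, because the corresponding
  Hermitian symmetric spaces have rank $2$ and $3$.
 \end{itemize}
 There remain the spin weight of $B_3$ and the short root of $G_2$.
 \qed

 For $0\neq y\in\n_{-1}$ consider the closure $C_y$ of the curve
 $t\mapsto\exp(ty)\cdot p$. It is an orbit closure of $\l^\vee$. Let $k(y)$ be
 its $L$--degree and $z(y)$ its other end, which has level $2-k(y)$. Along $C_y$
 we have
 \begin{equation}\label{curve}
  \varepsilon\;=\;\exp(t\,\ad\,y)\,e\,,\qquad\varphi\;=\;e\,.
 \end{equation}
 Thus $\varphi$ vanishes at $z(y)$ to order $k(y)$ on the normalization of
 $C_y$. In particular $z(y)\notin O$ and $k(y)\leq3$. The polynomial
 $\exp(t\,\ad\,y)\,e$ has degree at most $k(y)$, and its coefficient of
 $t^{k(y)}$ is $\varepsilon(z(y))$.

 \begin{Lemma}\label{weightvectors}
  The algebra $\s$ is of type $G_2$ or $B_3$, and $\n$ is the sum of
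  $U\otimes\C^j$ and a trivial $\s$--module. Every weight vector
  $y\in\n_{-1}$ has $k(y)=1$.
 \end{Lemma}

 \proof
 Let $y$ have weight $\mu-\l$, so that $\mu$ is the weight of $[y,e]\in\n_1$.
 Then $z=z(y)$ is $T$--fixed of weight $\nu=\l+k(\mu-\l)$, where $k=k(y)$. If
 $\nu=0$, then $k=2$ and $\l=2\mu$. This is impossible, since outside type $C$
 the highest root is not divisible by two in the weight lattice. So
 Lemma~\ref{levelone}(c) applies.

 All weights of $\n$ have $\alpha$--levels in $[-1,1]$. For $B_3$ with
 $\l=\epsilon_1+\epsilon_2$ this leaves
 $\mu\in\{\epsilon_1,\epsilon_2,\nu_1,\nu_2\}$, where
 $\nu_{1,2}=\frac12(1,1,\pm1)$. The weight $\nu$ is a spin weight only if
 $\mu=\nu_i$ and $k=1$. For $G_2$ the weight $\mu$ is one of the short roots
 $\nu_1,\nu_2$, say $\mu=\nu_1$. In both cases the statement about $\n$ follows.
 For $G_2$ the value $k=3$ would make $\nu$ a long root, so it remains to
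 exclude $k=2$.

 In that case $\nu=\nu_1-\nu_2$. The long root $\beta=\nu_1-2\nu_2$ has
 $\<\nu,\beta^\vee>=1$. Let $Z$ be the component through $z$ of the fixed locus
 of the identity component of $\ker\nu_2\subset T$. It is smooth, and it contains
 both $C_y$ and the curve from $z$ to $p_\beta$. On $Z$ the map $\varphi$ takes
 values in the root spaces of the string $\beta,\nu,\nu_1,\l$. Their sum meets
 $\Nil$ in the cone over a twisted cubic. So the corresponding components of
 $\varphi$ satisfy, after normalization,
 $$
  \varphi_\nu^3\;=\;\varphi_\beta^2\,\varphi_\l\,.
 $$
 At $z$ the component $\varphi_\beta$ has multiplicity one on $Z$. The component
 $\varphi_\l$ has multiplicity one or two, since it vanishes to order two along
 $C_y$. By the equation its multiplicity is one. Then the image of $d\varphi_z$
 contains $e_\l$ as well as $e_\beta$. As $\l-\beta=3\nu_2$ is not a root, this
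 contradicts Lemma~\ref{levelone}(b).
 \qed

 \begin{Lemma}\label{allvectors}
  Every non--zero $y\in\n_{-1}$ has $k(y)=1$.
 \end{Lemma}

 \proof
 Write $y=y_1+y_2$ with $y_i$ of weight $\nu_i-\l$. We may assume that both
 are non--zero. They commute, since $\n_{-2}=0$, and $(\ad\,y_i)^2e=0$ by
 Lemma~\ref{weightvectors}. Hence $(\ad\,y)^3e=0$, and
 Lemma~\ref{levelone}(a) excludes $k(y)=3$.

 Suppose that $k(y)=2$. The closure of $\exp(\C y_1+\C y_2)\cdot p$ is a
 surface with a dense $T$--orbit. Its weight polygon has the vertex $\l$, with
 neighbouring vertices $\nu_1$ and $\nu_2$, and its lowest level is $0$. All its
 vertices lie in $\l-\N\nu_1-\N\nu_2$. So the polygon is the parallelogram with
 fourth vertex $0$, and $z=z(y)$ is a $T$--fixed point of weight $0$.

 The weights of $T_zX$ have $\alpha$--levels in $[-1,1]$ for every long root
 $\alpha$. Indeed, a weight of $\alpha$--level at least two would give an orbit
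 of $\alpha^\vee$ with non--trivial stabilizer running from $z$ to $p_\alpha$.
 Since $\g_{-2}$ is one--dimensional, there is only one such orbit ending at
 $p_\alpha$. It lies in the orbit of $p_\alpha$ under the $\mathbf{SL}_2$ of
 $\alpha$, and it starts at $p_{-\alpha}\neq z$.

 In particular no long root is a weight of $T_zX$. So the vector fields $e$ and
 $f$ vanish at $z$, and $d\varphi_z=0$ by Lemma~\ref{levelone}(b). The quadratic
 part of $\varphi$ at $z$ is thus a well--defined symmetric bilinear map
 $$
  q:\;T_zX\times T_zX\longrightarrow\s\,,\qquad q(a,a)\in\Nil\,,
 $$
 which is equivariant for $T$, $e$ and $f$. The curve $C_y$ leaves $z$ smoothly
 in a direction $a$ of level one, and $q(a,a)$ is a non--zero multiple of $e$.
 So there are weight vectors $a_1,a_2$ of level one with $q(a_1,a_2)=e$. Applying
 $f$ gives $q(fa_1,a_2)+q(a_1,fa_2)=-h$. We may assume $q(a_1,fa_2)\neq0$.

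 If $a_1$ has weight $\mu$, then $fa_2$ has weight $-\mu$, and $q(a_1,fa_2)$
 lies in the Cartan subalgebra $\t$. The weights $\pm2\mu$ have level $\pm2$ and
 differ from $\pm\l$, so they are not roots. Hence $q(a_1,a_1)=q(fa_2,fa_2)=0$,
 and
 $$
  q(a_1+fa_2,\,a_1+fa_2)\;=\;2\,q(a_1,fa_2)\;\in\;\t\setminus\{0\}\,.
 $$
 This element is semisimple and cannot lie in $\Nil$.
 \qed

 \proofof{Proposition \ref{classification}}
 By Lemma~\ref{allvectors} we have $\varepsilon(z(y))=[y,e]$. So $\varepsilon$
 maps a subset of $X\setminus O$ onto $S\cdot\P(\n_1)$, where
 $\n_1=U_1\otimes\C^j$. If $j\geq2$, a general element of $\n_1$ determines the
 plane $U_1$, whose stabilizer in $S$ is the maximal parabolic subgroup $P$.
 Then $S\cdot\P(\n_1)$ has dimension $\dim W+2j-1=N-1$. This contradicts the
 codimension of $X\setminus O$, so $j=1$.

 By (\ref{curve}) the orbit $O$ now contains the points $[e+u]$ with $u\in U_1$.
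 So it contains the $N$--dimensional set $V\subset\P(\s\oplus U)$ of
 Section~\ref{examples}, and it is contained in the closure $\overline V$,
 which is $X_7$ or $X_9$. The complement of $O$ has codimension at least two
 both in $X$ and in $\overline V$. Two Fano manifolds which are isomorphic in
 codimension one have the same anticanonical ring. Therefore
 $X\cong\overline V$.
 \qed

\end{document}
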